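\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bfG}{{\mathbf G}}
\newcommand{\hG}{\widehat{\mathbf G}}
\newcommand{\bfH}{{\mathbf H}}
\newcommand{\bfM}{{\mathbf M}}
\newcommand{\bfS}{{\mathbf S}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
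\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\begin{document}
\title{Cocycles of Chevalley groups over rings and applications to measure equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\bfG$ be a Chevalley group of rank at least two, and let $A$ be a subring of a finitely generated field of characteristic zero which contains a transcendental element.
We prove that every countable group measure equivalent to $\bfG(A)$ is virtually isomorphic to it, and that every free ergodic probability measure preserving action of $\bfG(A)$ is orbit equivalence superrigid.
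This applies to the universal lattices $\SL_n(\bbZ[t_1,\dots,t_d])$ with $n\geq 3$ and $d\geq1$, and it is false for $\SL_n(\bbZ)$.
The main step is a Borel--Tits theorem for measurable cocycles. Its proof relies on algebraic representations of ergodic actions over valued fields which are not local.
\end{abstract}

\section{Introduction}

This paper is about super-rigidity for linear groups over fields which are neither local nor global.
Margulis' theorem describes the representations of a higher rank lattice over local fields.
Zimmer extended it to measurable cocycles \cite{zimmer}, and Furman deduced from this extension a description of all the groups that are measure equivalent to such a lattice \cite{furmanME}.
Bader and Furman \cite{BF}, using the work of Bader, Duchesne and L\'ecureux \cite{BDL}, then allowed the target group to be defined over any complete separable valued field.
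Here we let the \emph{acting} group be defined over an arbitrary ring of characteristic zero as well.
For homomorphisms this is the subject of the Borel--Tits theorem \cite{BT} and of its versions for rings \cite{rapinchuk}.
We prove a measurable counterpart, and use it to determine the measure equivalence classes of these groups.

\begin{setup}\label{setup}
Throughout, $\bfG$ is the adjoint Chevalley group of an irreducible root system $\Phi$ of rank at least two, and $A$ is a countable integral domain of characteristic zero, with fraction field $K$.
We write $E(A)$ for the subgroup of $\bfG(A)$ generated by the root subgroups, and we fix a group $\Gamma$ with
\[ E(A)\leq \Gamma\leq \bfG(A). \]
We set $\Lambda=E(\bbZ)\leq\Gamma$.
\end{setup}

Typical examples are $\Gamma=\PSL_n(A)$ and $\Gamma=\PGL_n(A)$ for $n\geq 3$. The ring $A$ may be a field.

\begin{convention}
Boldface letters stand for algebraic groups.
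We regard $\bfG$ as the identity component of $\hG=\Aut(\frg)$, where $\frg$ is its Lie algebra, and we write elements of $\hG$ as matrices in a Chevalley basis.
A ring homomorphism is applied to a matrix entry by entry.
\end{convention}

Recall that a \emph{coupling} of two countable groups is a standard $\sigma$-finite measure space with commuting measure preserving actions of these groups, each of which is free and has a fundamental domain of finite positive measure.
Groups which admit a coupling are \emph{measure equivalent}.
There are two basic sources of examples: groups which are commensurable up to finite kernels, and lattices in a common locally compact group.
The second source makes $\SL_n(\bbZ)$ measure equivalent to the cocompact lattices of $\SL_n(\bbR)$.
Our main theorem shows that beyond number fields only the first source remains.

\begin{theorem}\label{main}
Assume that $K$ is not a number field and that $\Aut(K)$ is countable.
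Let $\Delta$ be a countable group which is measure equivalent to $\Gamma$.
Then there is a homomorphism $\Delta\to\hG(K)\rtimes\Aut(K)$ whose kernel is finite and whose image is commensurable with $\Gamma$.
\end{theorem}

The hypothesis holds whenever $K$ is finitely generated and contains a transcendental element.
Thus the theorem covers Shalom's universal lattices $\SL_n(\bbZ[t_1,\dots,t_d])$ \cite{shalom} for $n\geq3$ and $d\geq 1$, and simple groups such as $\PSL_n(\bbQ(t))$.
It also covers $\PSL_n(\overline{\bbQ}\cap\bbR)$, which is an increasing union of arithmetic lattices.
No integrability condition is imposed on the coupling.

The first groups known to be rigid in this strong sense were the mapping class groups, by a theorem of Kida \cite{kidaMCG}.
Later examples include certain amalgams of higher rank lattices \cite{kidaAmalgam} and $\operatorname{Out}(F_N)$ \cite{GH}.
We know of no earlier result of this kind for any of the groups in Theorem~\ref{main}.

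When both groups are of the above form, we need no assumption on the automorphisms of the fields.

\begin{theorem}\label{classification}
Let $(\bfG_1,A_1,K_1,\Gamma_1)$ and $(\bfG_2,A_2,K_2,\Gamma_2)$ be as in Setup~\ref{setup}, and assume that one of $K_1,K_2$ is not a number field.
If $\Gamma_1$ and $\Gamma_2$ are measure equivalent, then $\bfG_1=\bfG_2$, and there are a field isomorphism $\phi:K_1\to K_2$ and an element $\theta\in\hG_2(K_2)$ such that $\theta\phi(\Gamma_1)\theta^{-1}$ is commensurable with $\Gamma_2$.
If $A_1$ and $A_2$ are integrally closed, then $\phi(A_1)=A_2$.
\end{theorem}

\begin{corollary}
Let $A,B$ be countable integrally closed domains of characteristic zero, where $A$ is not contained in a number field, and let $m,n\geq 3$.
Then $\SL_n(A)$ and $\SL_m(B)$ are measure equivalent if and only if $m=n$ and $A\simeq B$.
\end{corollary}

For comparison, all the groups $\SL_3(\calO)$, with $\calO$ the ring of integers of a real quadratic field, are lattices in $\SL_3(\bbR)^2$ and hence measure equivalent.

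\subsection{Applications to orbit equivalence}

Two free ergodic probability measure preserving actions are \emph{stably orbit equivalent} if their orbit relations become isomorphic after restriction to sets of positive measure.
They are \emph{virtually conjugate} if, after division by finite normal subgroups, they are induced from conjugate actions of finite index subgroups.

\begin{corollary}\label{OE}
Let $K$ be as in Theorem~\ref{main}, and consider any free ergodic probability measure preserving action of $\Gamma$.
Every free ergodic probability measure preserving action of a countable group which is stably orbit equivalent to it is virtually conjugate to it.
\end{corollary}

For a lattice $\Gamma$ in a higher rank simple Lie group $G$, Furman obtains this conclusion for actions without a factor of the form $G/\Gamma'$, and that restriction is necessary \cite{furmanOE}.
Corollary~\ref{OE} has no exceptions.

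\subsection{Cocycles with values in countable linear groups}

The results above come from a super-rigidity theorem in which the target carries the discrete topology.

\begin{definition}
A cocycle over a probability measure preserving action of $\Gamma$ is \emph{degenerate} if, over almost every ergodic component of $\Lambda$, its restriction to $\Lambda$ is cohomologous to a cocycle with values in a finite subgroup.
\end{definition}

\begin{theorem}\label{cocycle}
Let $\Gamma$ act ergodically on a standard probability space $X$, preserving the measure.
Let $L$ be a countable field of characteristic zero, and $\bfH$ an adjoint simple Chevalley group with $\dim\bfH\leq\dim\bfG$.
Let $c:\Gamma\times X\to\bfH(L)$ be a measurable cocycle which is not degenerate.
Then $\bfH=\bfG$, and one of the following holds.
\begin{enumerate}
\item There is a number field $F\subset\overline L$ such that $c$ is cohomologous in $\bfG(\overline L)$ to a cocycle with values in $\bfG(F)$.
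\item There are a ring homomorphism $\phi:A\to L$ and a measurable map $\psi:X\to\hG(L)$ such that, for every $\gamma\in\Gamma$ and almost every $x$,
\[ c(\gamma,x)=\psi(\gamma x)\,\phi(\gamma)\,\psi(x)^{-1}. \]
\end{enumerate}
\end{theorem}

\begin{example}
The first alternative cannot be omitted, even for $A=\bbZ[t]$.
Any homomorphism $\bbZ[t]\to\bbR$ makes $E(A)$ act ergodically on $\bfG(\bbR)^0/\Lambda$.
A Borel section $\sigma$ of $\bfG(\bbR)^0\to\bfG(\bbR)^0/\Lambda$ defines a cocycle with values in $\Lambda$.
It is not of the second kind: by Lemma~\ref{unique} below $\psi$ would equal $\sigma^{-1}$, whose distribution has no atoms.
\end{example}

For mixing actions, the method of \cite{BF} gives cocycle super-rigidity for groups generated by a chain of commuting subgroups, with a conjugating map that takes values in the points of a complete valued field.
Two difficulties separate this from Theorem~\ref{cocycle}.
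The root subgroups of $\Gamma$ need not act ergodically, and there is no ambient Lie group to which one could induce in order to repair this.
Also, the conjugating map has to be shown to be rational, which is false for lattices.

We deal with the first difficulty by applying Zimmer's theorem to $\Lambda$ alone.
The commutation relations then force the resulting conjugating map to work for all of $\Gamma$.
For the second, we show that the restriction of $c$ to $\Lambda$ can be defined over a number field $F$.
Two complex embeddings which agree on $F$ therefore have the same conjugating map, and comparing them shows that this map takes only countably many values.

The descent to $F$ is where valued fields such as $\bbQ(\!(1/t)\!)$ enter.
Boundedness at the $p$-adic places does not control degrees: the polynomials $(j!\,t)^j$ are bounded at every $p$-adic value of $t$.
So we use the main results of \cite{BDL} for fields that are not locally compact.

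We do not treat positive characteristic or non-split groups.
In Theorem~\ref{cocycle} we do not treat targets of dimension larger than $\dim\bfG$; they are not needed for the applications.

\subsection{The structure of the paper}

Section~\ref{prelim} gathers facts on Chevalley groups and on cocycles.
Section~\ref{arith} is concerned with cocycles of $\Lambda$, and its main result is Proposition~\ref{integral}.
In Section~\ref{complex} we pass from $\Lambda$ to $\Gamma$, for cocycles with complex values.
Theorem~\ref{cocycle} is proved in Section~\ref{rational}, and the remaining results in Section~\ref{ME}.

\section{Preliminaries}\label{prelim}

\subsection{Chevalley groups}

We refer to \cite{steinberg} for the basic theory.
Let $e_\alpha$, $\alpha\in\Phi$, be the root vectors of the Chevalley basis, and put $u_\alpha(t)=\exp(t\ad e_\alpha)$.
If $\Phi$ has a single root length, all roots are called long.

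The group $\Lambda$ is a lattice in $\bfG(\bbR)^0$, so it has property (T).
It is generated by the elements $u_{\pm\beta}(1)$ with $\beta$ simple, and it contains representatives of the Weyl group.
By a theorem of Taddei \cite{taddei}, $E(A)$ is normal in $\bfG(A)$.

The groups $u_\alpha$ and $u_\beta$ commute when $\alpha+\beta\notin\Phi\cup\{0\}$.
The graph on $\Phi$ defined by this condition is connected.
Indeed, consecutive roots of an irreducible system of rank two are adjacent in it, and any two non-orthogonal roots lie in such a subsystem.

\begin{lemma}\label{centralizer}
Let $\theta\in\hG(\bbC)$ and let $L\subset\bbC$ be a subfield.
\begin{enumerate}
\item If $\theta$ commutes with a non-trivial element of $u_\alpha(\bbC)$ for every root $\alpha$, with at most one exception, then $\theta=1$.
\item If for every root $\alpha$ there is $t\in L^\times$ with $\theta u_\alpha(t)\theta^{-1}\in\bfG(L)$, then $\theta\in\hG(L)$.
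\item Fix a positive system, with highest root $\alpha$. If $\theta$ commutes with $u_\beta(1)$ for all $\beta>0$, then $\theta\in u_\alpha(\bbC)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\theta u_\alpha(t)\theta^{-1}=\exp(t\ad\theta e_\alpha)$.
The root vectors generate $\frg$ even if one of them is omitted, so (1) and (2) follow by taking logarithms.

In (3), $\theta$ fixes pointwise the Lie algebra $\mathfrak n$ of the maximal unipotent subgroup $N$ of the positive system.
So it normalizes the Borel subgroup, and it is the product of a diagram automorphism, an element of the torus and an element of $N$.
The first two factors are trivial, because $\theta$ acts trivially on $\mathfrak n/[\mathfrak n,\mathfrak n]$.
Thus $\theta$ lies in the center of $N$, which is $u_\alpha(\bbC)$.
\end{proof}

Let $\alpha$ be a long root.
Under the corresponding copy of $\SL_2$, the module $\frg$ is the sum of one adjoint module, some two-dimensional modules and some trivial modules.
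Hence
\begin{equation}\label{trace}
\tr\big(u_\alpha(a)u_{-\alpha}(a')\big)=p(aa'),\qquad p(t)=(2+t)^2+r(2+t)+s,
\end{equation}
with integers $r\geq0$ and $s$.
Note that $p$ is monic and $p'(0)\neq0$.

\begin{lemma}\label{tracefield}
The traces of the elements of any finite index subgroup of $\Gamma$ generate the field $K$.
\end{lemma}

\begin{proof}
The subgroup contains $u_{\pm\alpha}(mA)$ for some $m\geq1$.
So for $a\in A$, the field generated by the traces contains $p(jm^2a)$ for all $j\in\bbZ$.
By interpolation in $j$ it contains $p'(0)m^2a$.
\end{proof}

\subsection{Cocycles}

From now on an \emph{$R$-space} is a standard probability space with a measure preserving action of the group $R$.
All maps are measurable, and identities hold almost everywhere.

Let $c:R\times X\to H$ be a cocycle and $V$ an $H$-space.
A map $f:X\to V$ is \emph{equivariant} if $f(rx)=c(r,x)f(x)$.
We use the following standard facts without further comment.

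\begin{itemize}
\item Suppose that $X$ is ergodic, and that $V$ is countable or has locally closed orbits.
Then an equivariant map takes its values in a single orbit, and $c$ is cohomologous to a cocycle with values in a point stabilizer.
By \cite[Proposition~2.2]{BDL}, this applies to the $k$-points of an algebraic action over any complete separable valued field $k$.
\item If $R$ is a lattice in $G$, then $c$ induces a cocycle over the $G$-space $G\times_RX$, and the equivariant maps for the two cocycles correspond to each other \cite[\S4.2]{zimmer}.
\item For a non-ergodic action, the ergodic components that carry an equivariant map to a given standard Borel space $V$ form a measurable set.
On that set the maps can be chosen so as to form a single measurable map \cite{FMW}.
\end{itemize}

A cocycle into $\bfS(k)$ is \emph{Zariski dense} if it has no equivariant map to $(\bfS/\bfM)(k)$, for any proper $k$-subgroup $\bfM$.
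A cocycle is \emph{compact} if it is cohomologous to one with values in a compact subgroup.

\begin{theorem}[Zimmer {\cite[Theorems~5.2.5 and 9.1.1]{zimmer}}]\label{zimmerthm}
Let $Z$ be an ergodic $\Lambda$-space.
\begin{enumerate}
\item A Zariski dense cocycle from $\Lambda\times Z$ to an adjoint simple complex group $\bfS(\bbC)$ is either compact, or cohomologous to the restriction of a non-trivial algebraic homomorphism $\bfG\to\bfS$.
\item A cocycle from $\Lambda\times Z$ to a second countable amenable locally compact group is compact.
\end{enumerate}
\end{theorem}

The next result is \cite[Theorem~6.1]{BDL}, stated with the metric space that is constructed in its proof.
We write $I(E)$ for the space of homothety classes of norms on a finite dimensional $k$-vector space $E$.

\begin{theorem}[Bader--Duchesne--L\'ecureux]\label{BDLthm}
Let $k$ be a complete separable valued field of characteristic zero.
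Let $\bfS$ be an adjoint absolutely simple $k$-group, with Lie algebra $E$.
Every Zariski dense cocycle into $\bfS(k)$ over an ergodic action of an amenable group admits an equivariant map to $\Prob(I(E))$.
\end{theorem}

We also need a well-known consequence of property (T).

\begin{lemma}\label{union}
Let $Z$ be an ergodic $\Lambda$-space, and let $P$ be a Polish group which is an increasing union of open subgroups $P_m$.
Every cocycle $c:\Lambda\times Z\to P$ is cohomologous to one with values in some $P_m$.
\end{lemma}

\begin{proof}
The cocycle defines a unitary representation of $\Lambda$ on $L^2(Z,\ell^2(P/P_m))$.
Let $\xi_m$ be the constant function whose value is the Dirac mass at the trivial coset.
For each $\lambda\in\Lambda$, the number $\|\lambda\xi_m-\xi_m\|^2$ is twice the measure of $\{z: c(\lambda,z)\notin P_m\}$, so it tends to $0$.

By property (T), for $m$ large there is an invariant vector $\eta$ with $\|\eta-\xi_m\|<1/2$.
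The set of $z$ for which $|\eta(z)|$ attains its maximum at exactly one point is invariant and has positive measure, so it is conull.
That point defines an equivariant map $Z\to P/P_m$.
\end{proof}

\subsection{Recurrence and unipotent elements}

\begin{lemma}\label{recurrence}
Let $T$ preserve a probability measure on $X$, and let $u$ be a unipotent transformation of a complex projective space $\mathbb P$.
If $f:X\to\mathbb P$ satisfies $f(Tx)=uf(x)$, then $f(x)$ is fixed by $u$ for almost every $x$.
\end{lemma}

\begin{proof}
For every $v\in\mathbb P$ the sequence $u^mv$ converges to a fixed point of $u$.
By Poincar\'e recurrence, $f(x)$ is almost surely a limit point of the sequence $u^mf(x)$.
\end{proof}

Linear representations and homogeneous spaces of a linear algebraic group embed equivariantly in projective spaces, so the lemma applies to them as well.

\begin{lemma}\label{unique}
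Let $X$ be a $\Lambda$-space, and let $\psi,\psi':X\to\hG(\bbC)$ satisfy
\[ \psi(\lambda x)\lambda\psi(x)^{-1}=\psi'(\lambda x)\lambda\psi'(x)^{-1}\qquad(\lambda\in\Lambda). \]
Then $\psi=\psi'$.
\end{lemma}

\begin{proof}
The map $f=\psi^{-1}\psi'$ satisfies $f(\lambda x)=\lambda f(x)\lambda^{-1}$.
Apply Lemma~\ref{recurrence} to each $u_\alpha(1)$, and then Lemma~\ref{centralizer}(1).
\end{proof}

\section{On cocycles of the arithmetic subgroup}\label{arith}

In this section $Z$ is an ergodic $\Lambda$-space.
Our aim is to show that a cocycle from $\Lambda\times Z$ to a countable linear group can be made integral.
For closely related arithmeticity results see \cite{zimmerJAMS}.

\subsection{Discretely valued fields}

Let $k$ be a complete discretely valued field of characteristic zero, with countable residue field.
Let $\calO$ be its valuation ring and $\varpi$ a uniformizer.
The field $k$ is separable, so a finite dimensional $k$-vector space contains only countably many $\calO$-lattices.

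The following lemma is a case of the cocycle super-rigidity of Bader and Furman \cite{BF}.
We give a proof, using their argument with commuting subgroups, which becomes short in this case.

\begin{lemma}\label{simplebounded}
Let $\bfS$ be a split adjoint simple $k$-group, and let $c:\Lambda\times Z\to\bfS(k)$ be a Zariski dense cocycle.
Then there is an equivariant map from $Z$ to a countable $\bfS(k)$-set whose point stabilizers are open and bounded.
\end{lemma}

\begin{proof}
We induce to $G=\bfG(\bbR)^0$, and denote by $X$ the induced space and again by $c$ the induced cocycle.
By Moore's theorem each root group $T_\alpha=u_\alpha(\bbR)$ is ergodic on $X$.
If $f$ is a $T_\alpha$-equivariant map and $s\in G$ centralizes $T_\alpha$, then
\[ f_s(x)=c(s,x)^{-1}f(sx) \]
is $T_\alpha$-equivariant too.

We first show that the restriction of $c$ to each $T_\alpha$ is Zariski dense.
Consider all triples $(\alpha,\bfM,f)$ in which $f:X\to(\bfS/\bfM)(k)$ is $T_\alpha$-equivariant.
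Choose one for which the dimension of $\bfM$, and then its number of components, is minimal.
We may assume that $f$ takes its values in the $\bfS(k)$-orbit of the base point $o$.

Let $T_\beta$ commute with $T_\alpha$, and let $s\in T_\beta$.
The pair $(f,f_s)$ takes its values in the orbit of a single point $(o,y)$.
By minimality the stabilizer of this point is all of $\bfM$.
Hence $y$ lies in $N=(N_\bfS(\bfM)/\bfM)(k)$, and $f_s=f\cdot y$.
The assignment $s\mapsto y$ is a measurable, hence continuous, homomorphism from $T_\beta\simeq\bbR$ to the totally disconnected Polish group $N$.
So it is trivial.

Thus $f$ is $T_\beta$-equivariant, and $(\beta,\bfM,f)$ is again a minimal triple.
The commutation graph of $\Phi$ is connected, so $f$ is $G$-equivariant.
Therefore $\bfM=\bfS$, as claimed.

Fix a root $\alpha$.
Theorem~\ref{BDLthm} now gives a $T_\alpha$-equivariant map $X\to\Prob(I(E))$, where $E$ is the Lie algebra of $\bfS$.
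Let $\mathcal V$ be the countable set of homothety classes of lattices in $E$.
For a norm on $E$ and $r>0$, the $\calO$-span $\calL_r$ of the open ball of radius $r$ is a lattice, and $\calL_{|\varpi|r}=\varpi\calL_r$.
Push the Haar probability measure of $\bbR_{>0}/|\varpi|^{\bbZ}$ forward by $r\mapsto[\calL_r]$.
This defines an equivariant Borel map $I(E)\to\Prob(\mathcal V)$, and by integration a map $\Prob(I(E))\to\Prob(\mathcal V)$.

Taking the atoms of maximal mass, we obtain a $T_\alpha$-equivariant map $f:X\to\mathcal F$, where $\mathcal F$ is the set of non-empty finite subsets of $\mathcal V$.
Since $\bfS(k)\leq\SL(E)$, the stabilizers of points of $\mathcal F$ are open and bounded.

Let $T_\beta$ commute with $T_\alpha$.
For $s\in T_\beta$ the set $\{f_s=f\}$ is $T_\alpha$-invariant, so it is null or conull.
Its measure depends continuously on $s$, being a matrix coefficient of the unitary representation on $L^2(X,\ell^2(\mathcal F))$.
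Hence $f$ is $T_\beta$-equivariant.
By connectedness of the graph, $f$ is $G$-equivariant, and it descends to $Z$.
\end{proof}

\begin{proposition}\label{lattices}
Every cocycle $c:\Lambda\times Z\to\GL_N(k)$ admits an equivariant map to the set of lattices in $k^N$.
\end{proposition}

\begin{proof}
We may replace $k$ by a finite extension, since a lattice over the extension meets $k^N$ in a lattice.
We may also replace $Z$ by a finite ergodic extension, since we can add up the lattices in each fiber.

Among all such replacements, choose one over which $c$ is cohomologous to a cocycle into $\bfM(k)$, with $\bfM\leq\GL_N$ of minimal dimension.
After further replacements, $\bfM$ is connected and its quotient $\overline\bfM$ by the unipotent radical is split.
There is an isogeny
\[ \overline\bfM\to\bfS_1\times\dots\times\bfS_l\times\mathbb G_m^r \]
in which the $\bfS_i$ are adjoint and simple.

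By minimality, the projection of $c$ to each $\bfS_i(k)$ is Zariski dense, so Lemma~\ref{simplebounded} applies to it.
The projection to $(k^\times/\calO^\times)^r=\bbZ^r$ is a coboundary by Theorem~\ref{zimmerthm}(2).
Together these give an equivariant map to a countable $\bfM(k)$-set.
So we may assume that $c$ takes its values in a subgroup whose image in $\prod\bfS_i(k)\times(k^\times)^r$ is bounded.
Isogenies are finite morphisms, so its image in $\overline\bfM(k)$ is bounded too \cite[Lemma~4.5]{BDL}.

This subgroup therefore preserves a lattice in each composition factor of the $\bfM$-module $k^N$.
In a suitable basis, $c$ takes its values in the group $P$ of block upper triangular matrices whose diagonal blocks lie in the groups $\GL_{N_j}(\calO)$.
The stabilizers in $P$ of the lattices $\bigoplus_j\varpi^{mj}\calO^{N_j}$, $m\geq0$, form an increasing sequence of open subgroups with union $P$.
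We conclude by Lemma~\ref{union}.
\end{proof}

\subsection{Countable fields}

The way valuations are combined in the next proof is modelled on \cite{GHW}.

\begin{proposition}\label{integral}
Let $L$ be a countable field of characteristic zero, and let $H\leq\GL_N(L)$.
Every cocycle $c:\Lambda\times Z\to H$ is cohomologous to one with values in a subgroup $\Sigma\leq H$ whose matrix entries lie in a finitely generated additive subgroup of $L$.
\end{proposition}

\begin{proof}
By Lemma~\ref{union} we may assume that $H$ is finitely generated.
Then $H\leq\GL_N(B)$ for a finitely generated integrally closed domain $B$.
Embed $\operatorname{Spec}B$ as an open subscheme of a normal integral scheme $\mathcal Y$ which is projective over $\bbZ$.
Let $D_1,\dots,D_r$ be the prime divisors contained in the complement, and let $v_1,\dots,v_r$ be the corresponding valuations.
Their residue fields are countable.
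For every $m$, the group
\[ W_m=\{b\in B\mid v_i(b)\geq-m\text{ for all }i\} \]
consists of global sections of the coherent sheaf $\calO_{\mathcal Y}(m\sum D_i)$, so it is finitely generated.

Apply Proposition~\ref{lattices} to the completion at each $v_i$.
We get an equivariant map to a countable $H$-set, whose points are $r$-tuples of lattices.
So $c$ is cohomologous to a cocycle into the stabilizer $\Sigma$ of one such tuple.
The entries of $\Sigma$ are bounded at every $v_i$, and hence lie in some $W_m$.
\end{proof}

\subsection{The complex field}

\begin{proposition}\label{dichotomy}
Let $\bfH$ be an adjoint simple Chevalley group with $\dim\bfH\leq\dim\bfG$, and let $c:\Lambda\times Z\to\bfH(\bbC)$ be a cocycle.
Either $c$ is compact, or $\bfH=\bfG$ and $c(\lambda,z)=\psi(\lambda z)\lambda\psi(z)^{-1}$ for some $\psi:Z\to\hG(\bbC)$.
\end{proposition}

\begin{proof}
As above, choose a finite ergodic extension $Z'$ of $Z$ over which $c$ is cohomologous to a cocycle into a connected subgroup $\bfM\leq\bfH$ of minimal dimension.
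The projections of this cocycle to the adjoint simple quotients of $\bfM$ are Zariski dense.

Suppose that they are all compact.
Then over $Z'$ the cocycle reduces to an amenable subgroup, so it is compact by Theorem~\ref{zimmerthm}(2).
This gives an equivariant map from $Z'$ to the symmetric space of $\bfH(\bbC)$.
Taking barycenters along the fibers of $Z'\to Z$ shows that $c$ is compact.

Otherwise, by Theorem~\ref{zimmerthm}(1), $\bfG$ maps non-trivially to a simple quotient of $\bfM$.
Comparing dimensions gives $\bfM=\bfH\simeq\bfG$.
Then $c$ is Zariski dense and non-compact over $Z'$, hence also over $Z$.
By Theorem~\ref{zimmerthm}(1) it is cohomologous to the restriction of an automorphism of $\bfG$.
That automorphism is conjugation by an element of $\hG(\bbC)$, which we absorb into $\psi$.
\end{proof}

\section{From the integers to the ring}\label{complex}

The space $X$ below is ergodic for $\Gamma$, but $\Lambda$ and the root subgroups may be very far from ergodic.

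\begin{theorem}\label{extension}
Let $X$ be an ergodic $\Gamma$-space, let $\bfH$ be as in Proposition~\ref{dichotomy}, and let $c:\Gamma\times X\to\bfH(\bbC)$ be a cocycle.
Suppose that the restriction of $c$ to $\Lambda$ is non-compact over a set of ergodic components of positive measure.
Then $\bfH=\bfG$, and there are a ring homomorphism $\phi:A\to\bbC$ and a map $\psi:X\to\hG(\bbC)$ with
\[ c(\gamma,x)=\psi(\gamma x)\phi(\gamma)\psi(x)^{-1}\qquad(\gamma\in\Gamma). \]
\end{theorem}

\begin{proof}
By Proposition~\ref{dichotomy}, $\bfH=\bfG$, and there are a $\Lambda$-invariant set $X_0$ of positive measure and a map $\psi:X_0\to\hG(\bbC)$ with the following properties.
On $X_0$ we have $c(\lambda,x)=\psi(\lambda x)\lambda\psi(x)^{-1}$ for $\lambda\in\Lambda$.
On the complement of $X_0$, the restriction of $c$ to $\Lambda$ is compact.

For $g\in\Gamma$, let $D(g)$ be the largest subset of $X$ on which $c(g^m,\cdot)$ tends to infinity in measure as $m\to\infty$.
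It depends only on the cohomology class of $c$, because the action preserves the measure.
For the same reason, the identity
\[ c(\gamma g^m\gamma^{-1},\gamma x)=c(\gamma,g^mx)\,c(g^m,x)\,c(\gamma,x)^{-1} \]
gives $D(\gamma g\gamma^{-1})=\gamma D(g)$.
We have $D(u_\alpha(m))=X_0$ for every root $\alpha$ and every integer $m\neq0$.
Since $u_\alpha(A)$ centralizes $u_\alpha(1)$, it follows that $X_0$ is $E(A)$-invariant.

For $x\in X_0$ and $\gamma$ preserving $X_0$, put
\[ b(\gamma,x)=\psi(\gamma x)^{-1}c(\gamma,x)\psi(x). \]
This is a cocycle with values in $\hG(\bbC)$.
As $b(\lambda,x)=\lambda$ for $\lambda\in\Lambda$, it satisfies
\begin{equation}\label{conj}
b(\lambda\gamma\lambda^{-1},\lambda x)=\lambda\, b(\gamma,x)\,\lambda^{-1}\qquad(\lambda\in\Lambda).
\end{equation}

\medskip\noindent\emph{Step 1: long root groups are mapped to themselves.}
Let $\alpha$ be a long root, and choose a positive system in which it is the highest root.
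Then $u_\alpha(a)$ commutes with $u_\beta(1)$ for every $\beta>0$.
By \eqref{conj} and Lemma~\ref{recurrence}, $b(u_\alpha(a),x)$ commutes with all these elements.
By Lemma~\ref{centralizer}(3), we can write
\[ b(u_\alpha(a),x)=u_\alpha(\phi_\alpha(a,x)),\qquad\phi_\alpha(a,x)\in\bbC. \]
We record two invariance properties of the function $\phi_\alpha(a,\cdot)$.
\begin{itemize}
\item[(a)] It is invariant under $u_\beta(1)$ whenever $u_\beta$ commutes with $u_\alpha$. This follows from \eqref{conj}.
\item[(b)] It is invariant under $u_\beta(A)$ whenever $\beta\neq\alpha$ is long and $u_\beta$ commutes with $u_\alpha$.
To see this, apply $b$ to both sides of $u_\alpha(a)u_\beta(a')=u_\beta(a')u_\alpha(a)$ and compare the $\alpha$-coordinates.
\end{itemize}

\medskip\noindent\emph{Step 2: the function $\phi_\alpha(a,\cdot)$ is $\Lambda$-invariant.}
Keep the same positive system.
By (a), it remains to prove invariance under $\lambda=u_\delta(1)$, where $-\delta$ is a simple root which is not orthogonal to $\alpha$.
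By the list of extended Dynkin diagrams, such a root is long except in type $C$.
Thus the $\delta$-string through $\alpha$ is $\alpha,\dots,\alpha+d\delta$ with $d\in\{1,2\}$.
The root groups of this string commute with each other, and its last root $\beta=\alpha+d\delta$ is long.

Put $y_j=\lambda^je_\alpha$ for $0\leq j\leq d$.
These vectors commute and are linearly independent.
Taking the $d$-th finite difference in $j$ gives
\begin{equation}\label{difference}
ne_\beta=\sum_{j=0}^dm_jy_j,\qquad m_j=(-1)^j\binom dj,\quad n=\pm d!\,.
\end{equation}
Let $w_j(t)=\lambda^ju_\alpha(t)\lambda^{-j}=\exp(t\ad y_j)$.
Then
\[ u_\beta(na)=w_d(m_da)\cdots w_1(m_1a)\,u_\alpha(a). \]
By \eqref{conj} and Step 1, $b$ maps $w_j(A)$ into $w_j(\bbC)$.
Apply $b(\cdot,x)$ to the last identity and take logarithms. We get
\[ \phi_\beta(na,x)\,e_\beta=\phi_\alpha(a,x)\,y_0+s_1y_1+\dots+s_dy_d \]
for some scalars $s_j$.
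Comparing the coefficients of $y_0$ with \eqref{difference} gives
\[ \phi_\alpha(a,x)=n^{-1}\phi_\beta(na,x). \]
Since $u_\beta$ commutes with $u_\delta$, the right hand side is $\lambda$-invariant by (a).

\medskip\noindent\emph{Step 3: a family of ring homomorphisms.}
Let $\Gamma_0$ be the group generated by $\Lambda$ and the long root groups $u_\alpha(A)$.
By Step 2 and (b), $\phi_\alpha(a,\cdot)$ is invariant under $\Lambda$ and under one long root group.
The long root groups are all conjugate under $\Lambda$, so this function is $\Gamma_0$-invariant.
It follows that $b(\cdot,x)$ is a homomorphism on $\Gamma_0$, for almost every $x\in X_0$.

In particular $\phi_\alpha(\cdot,x)$ is additive.
Conjugating by representatives of the Weyl group shows that it does not depend on the long root $\alpha$.
We denote it by $\phi_x$, and note that $\phi_x(1)=1$.

Suppose that $\Phi$ is of type $B$, $C$ or $F_4$.
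Every short root is of the form $\alpha+\delta$, with $\alpha$ long and
\begin{equation}\label{B2}
[u_\alpha(t),u_\delta(s)]=u_{\alpha+\delta}(\pm st)\,u_{\alpha+2\delta}(\pm s^2t).
\end{equation}
Taking $s=1$ shows that $\Gamma_0=E(A)$, and that $b(u_\beta(a),x)=u_\beta(\phi_x(a))$ for short roots $\beta$ as well.
In type $G_2$, multiplying the analogous commutators for $s=1$ and $s=-1$ shows that $\Gamma_0$ contains $u_\beta(2A)$ for every short root $\beta$.
So in all types $\Gamma_0$ contains $u_\beta(2A)$ for every $\beta\in\Phi$.

The map $\phi_x$ is multiplicative.
In type $C$ this follows from \eqref{B2}.
In the other types it follows from the relation $[u_\alpha(t),u_\beta(s)]=u_{\alpha+\beta}(\pm st)$ for long roots at angle $2\pi/3$.
Thus $\phi_x:A\to\bbC$ is a ring homomorphism.
Moreover $b(\gamma,x)=\phi_x(\gamma)$ for $\gamma\in\Gamma_0$, as both sides are homomorphisms and they agree on generators.

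\medskip\noindent\emph{Step 4: the whole group.}
Let $\Gamma_1$ be the set of $\gamma\in\Gamma$ such that
\[ \gamma X_0=X_0,\qquad\phi_{\gamma x}=\phi_x,\qquad b(\gamma,x)=\phi_x(\gamma). \]
This is a subgroup containing $\Gamma_0$.
We claim that it contains every $\gamma\in\Gamma$ for which
\begin{equation}\label{almostnormal}
\gamma u_\beta(2A)\gamma^{-1}\subset\Gamma_1\quad\text{for all roots $\beta$, with at most one exception.}
\end{equation}

Let $\beta$ be a root which is not the exception, and put $u=u_\beta(2)$ and $g=\gamma u\gamma^{-1}$.
On $X_0$, the sequence $b(g^m,x)=\phi_x(\gamma)u^m\phi_x(\gamma)^{-1}$ tends to infinity.
So $X_0\subset D(g)=\gamma X_0$, and the two sets are equal since they have the same measure.

Now put $f(x)=\phi_{\gamma x}(\gamma)^{-1}b(\gamma,x)$.
For $h\in u_\beta(2A)$ we compute $b(\gamma h,x)$ in two ways:
\[ b(\gamma,hx)\,\phi_x(h)=\phi_{\gamma x}(\gamma h\gamma^{-1})\,b(\gamma,x). \]
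Since $\gamma h\gamma^{-1}\in\Gamma_1$, we have $\phi_{\gamma hx}=\phi_{\gamma x}$. Therefore
\[ f(hx)=\phi_{\gamma x}(h)\,f(x)\,\phi_x(h)^{-1}. \]
Take $h=u_\beta(2)$.
Lemma~\ref{recurrence} and Lemma~\ref{centralizer}(1) give $f=1$.
Then take $h=u_\beta(2a)$, which gives $\phi_{\gamma x}(a)=\phi_x(a)$.
This proves the claim.

By the commutator formula, every root element $\gamma=u_\delta(a)$ satisfies \eqref{almostnormal}, the exception being $\beta=-\delta$.
So $E(A)\leq\Gamma_1$.
As $E(A)$ is normal in $\Gamma$, every $\gamma\in\Gamma$ now satisfies \eqref{almostnormal}, and $\Gamma_1=\Gamma$.
By ergodicity, $X_0=X$ and $\phi_x$ does not depend on $x$.
\end{proof}

\section{Rationality of the conjugating map}\label{rational}

This section contains the proof of Theorem~\ref{cocycle}.
We begin with an elementary lemma.

\begin{lemma}\label{embeddings}
Let $L$ be a countable field of characteristic zero.
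\begin{enumerate}
\item For every finitely generated additive subgroup $W\leq L$, there are embeddings $\iota_1,\dots,\iota_m:L\to\bbC$ which together map $W$ onto a discrete subgroup of $\bbC^m$.
\item Let $F\subset L$ be a subfield, let $\iota:L\to\bbC$ be an embedding and let $y\in L\setminus F$.
There is an embedding $\iota'$ which agrees with $\iota$ on $F$ and satisfies $\iota'(y)\neq\iota(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w_1,\dots,w_m$ be a basis of $W$.
The span of the vectors $(\iota w_1,\dots,\iota w_m)$, taken over all embeddings $\iota$, is a subspace of $\bbC^m$ which is invariant under $\Aut(\bbC)$.
So it is defined over $\bbQ$.
As the $w_i$ satisfy no rational linear relation, it is all of $\bbC^m$.
Any $m$ embeddings which give a basis have the property required in (1).
For (2), note that the fixed field of $\Aut(\bbC/\iota F)$ is $\iota F$.
\end{proof}

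\begin{proof}[Proof of Theorem~\ref{cocycle}]
All embeddings below are embeddings of $\overline L$ in $\bbC$.

\medskip\noindent\emph{Step 1: some embedding satisfies the hypothesis of Theorem~\ref{extension}.}
For each of the countably many finitely generated subgroups $W\leq\overline L$, fix embeddings as in Lemma~\ref{embeddings}(1).
Suppose that none of them satisfies the hypothesis.
Then over almost every ergodic component $Z$ of $\Lambda$, the cocycle $\iota c$ is compact for all these embeddings $\iota$.

Fix such a $Z$.
By Proposition~\ref{integral}, we may assume that $c(\Lambda\times Z)$ lies in a subgroup $\Sigma\leq\bfH(L)$ with entries in some $W$.
Let $\iota_1,\dots,\iota_m$ be the embeddings attached to $W$.
Choose a set $Z_0\subset Z$ of positive measure on which the maps conjugating the $\iota_jc$ into compact groups are bounded.
Then the set $\{c(\lambda,z)\mid z\in Z_0,\ \lambda z\in Z_0\}$ is bounded under every $\iota_j$, so it is finite.
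Hence
\[ z\mapsto\{c(\lambda,z)^{-1}\mid\lambda\in\Lambda,\ \lambda z\in Z_0\} \]
is an equivariant map from $Z$ to the non-empty finite subsets of $\Sigma$.
Such subsets have finite stabilizers.
So $c$ is degenerate, which is a contradiction.

By Theorem~\ref{extension}, $\bfH=\bfG$, and there is an embedding $\iota$ with
\begin{equation}\label{standard}
\iota c(\gamma,x)=\psi(\gamma x)\phi(\gamma)\psi(x)^{-1},
\end{equation}
where $\phi:A\to\bbC$ is a ring homomorphism and $\psi:X\to\hG(\bbC)$.
In Steps 2 and 3 we are free to replace $c$ by a cocycle cohomologous to it in $\bfG(\overline L)$.
This multiplies $\psi$ by a map with countable range.

\medskip\noindent\emph{Step 2: the restriction to $\Lambda$ is defined over a number field.}
Let $Z$ be a typical ergodic component of $\Lambda$, and let $\Sigma$ be given by Proposition~\ref{integral}.

The group $\Sigma$ is Zariski dense in $\bfG$.
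Indeed, let $\bfM$ be the Zariski closure of $\iota\Sigma$.
By \eqref{standard} there is a map $f:Z\to(\hG/\bfM)(\bbC)$ with $f(\lambda z)=\lambda f(z)$.
By Lemma~\ref{recurrence} its values are fixed by all the $u_\alpha(1)$, hence by $\bfG$.
So $\bfM=\bfG$.

For $g\in\Sigma$ the ring $\bbZ[g]$ is finitely generated as an additive group, so $\tr g$ is algebraic.
These traces lie in a finite dimensional $\bbQ$-vector space, so they generate a number field.
By Vinberg's theorem \cite{vinberg}, a Zariski dense subgroup of $\bfG(\overline L)$ preserves a form of $\frg$ defined over the field generated by its traces.
This form splits over a finite extension $F$ of that field.
Hence $\Sigma$ is conjugate into $\bfG(F)$ by an element of $\hG(\overline L)$.
Since diagram automorphisms are defined over $\bbQ$, we can take this element in $\bfG(\overline L)$.

There are only countably many number fields in $\overline L$.
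We may therefore assume that there are a number field $F$ and a $\Lambda$-invariant set $X_1$ of positive measure with
\[ c(\Lambda\times X_1)\subset\bfG(F). \]

\medskip\noindent\emph{Step 3: comparing two embeddings.}
Let $\iota'$ be an embedding which agrees with $\iota$ on $F$.
Then $\iota'c=\iota c$ on $\Lambda\times X_1$, so Theorem~\ref{extension} applies to $\iota'c$.
It gives a pair $(\phi',\psi')$ as in \eqref{standard}.
By Lemma~\ref{unique}, $\psi'=\psi$ on $X_1$.
Therefore
\begin{equation}\label{compare}
\iota c(\gamma,x)^{-1}\,\iota'c(\gamma,x)=\psi(x)\,\phi(\gamma)^{-1}\phi'(\gamma)\,\psi(x)^{-1}\qquad\text{if }x,\gamma x\in X_1.
\end{equation}

Suppose first that $\phi'=\phi$ for every such $\iota'$.
Apply \eqref{compare} to the countably many embeddings provided by Lemma~\ref{embeddings}(2), one for each $y\in\overline L\setminus F$.
We find that $c(\gamma,x)\in\bfG(F)$ whenever $x,\gamma x\in X_1$.
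By ergodicity we can choose measurably $\gamma_x\in\Gamma$ with $\gamma_xx\in X_1$.
Then the cocycle
\[ c(\gamma_{\gamma x},\gamma x)\,c(\gamma,x)\,c(\gamma_x,x)^{-1}=c(\gamma_{\gamma x}\gamma\gamma_x^{-1},\gamma_xx) \]
takes its values in $\bfG(F)$.
This is the first alternative of the theorem.

Suppose now that $t=\phi'(a)-\phi(a)\neq0$ for some $\iota'$ and some $a\in A$.
Let $L'\subset\bbC$ be the countable field generated by $\iota\overline L$, $\iota'\overline L$ and $t$.
By Poincar\'e recurrence, for almost every $x\in X_1$ and every root $\alpha$ there is $m\geq1$ with $u_\alpha(ma)x\in X_1$.
Then \eqref{compare} gives
\[ \psi(x)u_\alpha(mt)\psi(x)^{-1}\in\bfG(L'). \]
By Lemma~\ref{centralizer}(2), $\psi(x)\in\hG(L')$.
So $\psi$ takes countably many values on $X_1$.
By \eqref{standard} and ergodicity, it takes countably many values on $X$.

\medskip\noindent\emph{Step 4: descent to $L$.}
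We remain in the second case, and return to the original cocycle $c$, with values in $\bfG(L)$.
It satisfies \eqref{standard} with a map $\psi$ of countable range.
Let $\theta$ be a value which $\psi$ takes on a set of positive measure.
By recurrence, for each root $\alpha$ there are $m\geq1$ and a set of positive measure on which $\psi(x)=\psi(u_\alpha(m)x)=\theta$.
Then \eqref{standard} gives $\theta u_\alpha(m)\theta^{-1}\in\bfG(\iota L)$.
By Lemma~\ref{centralizer}(2), $\theta\in\hG(\iota L)$.

Thus $\psi$ takes its values in $\hG(\iota L)$.
By \eqref{standard} again, $u_\alpha(\phi(a))\in\bfG(\iota L)$ for all $a\in A$, so $\phi(A)\subset\iota L$.
Applying $\iota^{-1}$ gives the second alternative.
\end{proof}

\section{Measure equivalence}\label{ME}

\subsection{Couplings and their cocycles}

Let $\Omega$ be a coupling of $\Gamma$ with a countable group $\Gamma'$, and let $X\subset\Omega$ be a fundamental domain for $\Gamma'$.
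For $\gamma\in\Gamma$ and $x\in X$ there is a unique $c(\gamma,x)\in\Gamma'$ such that the point $\gamma\cdot x=c(\gamma,x)\gamma x$ lies in $X$.
This defines a finite measure preserving action of $\Gamma$ on $X$ and a cocycle $c$.
The action is ergodic if $\Omega$ is ergodic for $\Gamma\times\Gamma'$.
Every coupling decomposes into ergodic ones \cite{furmanME}.

Let $H$ be a group containing $\Gamma'$, and let $\psi:X\to H$.
We extend $\psi$ to $\Omega$ by $\Psi(\gamma'x)=\gamma'\psi(x)$.
Then $\Psi$ is $\Gamma'$-equivariant, and
\begin{equation}\label{dictionary}
\Psi(\gamma\gamma'x)=\Psi(\gamma'x)\,c^\psi(\gamma,x)^{-1},\qquad\text{where }c^\psi(\gamma,x)=\psi(\gamma\cdot x)^{-1}c(\gamma,x)\psi(x).
\end{equation}

We will use the fact that an infinite subgroup of either group cannot preserve a subset of $\Omega$ of finite positive measure.

\begin{lemma}\label{atomic}
Let $\Omega$ be a coupling of $\Delta_1$ and $\Delta_2$.
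Let $H$ be a countable group containing $\Delta_1$, and let $\rho:\Delta_2\to H$ be a homomorphism.
Suppose that $\Psi:\Omega\to H$ satisfies $\Psi(\delta_1\delta_2\omega)=\delta_1\Psi(\omega)\rho(\delta_2)^{-1}$, and that $\Psi^{-1}(\theta)$ has positive measure.
Then $\ker\rho$ is finite, and $\theta\rho(\Delta_2)\theta^{-1}$ is commensurable with $\Delta_1$.
\end{lemma}

\begin{proof}
All the fibers over the double coset $C=\Delta_1\theta\rho(\Delta_2)$ have the same measure.
The union of the fibers over a set of representatives for $\Delta_1\backslash C$ has pairwise disjoint $\Delta_1$-translates, so it has finite measure.
Hence the fibers have finite measure and $\Delta_1\backslash C$ is finite.
The group $\ker\rho$ preserves each fiber, so it is finite.

The union of the fibers over a set of representatives for $C/\rho(\Delta_2)$ is moved off itself by every element of $\Delta_2\setminus\ker\rho$.
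So it also has finite measure, and $C/\rho(\Delta_2)$ is finite.
The finiteness of these two quotients is the asserted commensurability.
\end{proof}

\begin{proposition}\label{couplings}
Let $(\bfG',A',K',\Gamma')$ also be as in Setup~\ref{setup}, with $\dim\bfG'\leq\dim\bfG$, and let $\Omega$ be an ergodic coupling of $\Gamma$ and $\Gamma'$.
Then $\bfG'=\bfG$.
If $K'$ is not a number field, there are a field isomorphism $\phi:K\to K'$ and a map $\Psi:\Omega\to\hG(K')$ with
\[ \Psi(\gamma\gamma'\omega)=\gamma'\,\Psi(\omega)\,\phi(\gamma)^{-1}\qquad(\gamma\in\Gamma,\ \gamma'\in\Gamma'). \]
\end{proposition}

\begin{proof}
We view the cocycle $c$ of the coupling as taking its values in $\bfG'(K')$.

Suppose that $c$ is degenerate.
Then on a $\Lambda$-invariant subset of $X$ of positive measure, some $c^\psi$ maps $\Lambda$ into a fixed finite subgroup $Q$.
By \eqref{dictionary}, the map $\omega\mapsto\Psi(\omega)Q$ is $\Lambda$-invariant on the corresponding part of $\Omega$.
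It is $\Gamma'$-equivariant, and its target is countable with finite stabilizers.
So one of its fibers is a $\Lambda$-invariant set of finite positive measure, which is impossible.
Thus Theorem~\ref{cocycle} applies, and $\bfG'=\bfG$.

Assume that $K'$ is not a number field, and suppose that the first alternative of Theorem~\ref{cocycle} holds.
Then $\omega\mapsto\Psi(\omega)\bfG(F)$ is a $\Gamma$-invariant and $\Gamma'$-equivariant map to the countable set $\bfG(\overline{K'})/\bfG(F)$.
It sends the finite measure on $\Gamma\backslash\Omega$ to a finite $\Gamma'$-invariant measure, so $\Gamma'$ has a finite orbit.
A finite index subgroup of $\Gamma'$ is then conjugate into $\bfG(F)$.
By Lemma~\ref{tracefield}, $K'\subset F$, which is a contradiction.

So the second alternative holds.
By \eqref{dictionary} we obtain a ring homomorphism $\phi:A\to K'$ and a map $\Psi$ with the required equivariance.
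By Lemma~\ref{atomic}, $\phi$ has finite kernel on $\Gamma$.
That kernel contains $u_\alpha(\ker\phi)$, so $\phi$ is injective on $A$ and extends to $K$.
By the same lemma, a conjugate of $\phi(\Gamma)$ is commensurable with $\Gamma'$.
Lemma~\ref{tracefield} now gives $\phi(K)=K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classification}]
Take an ergodic coupling.
Ordering the two groups by dimension, Proposition~\ref{couplings} gives $\bfG_1=\bfG_2$.
The conclusion of the theorem is symmetric, so we may now assume that $K_2$ is not a number field.
Proposition~\ref{couplings} and Lemma~\ref{atomic} give $\phi$ and $\theta$.

Suppose that the rings are integrally closed.
Let $a\in A_1$, and put $g=u_\alpha(a)u_{-\alpha}(1)$ with $\alpha$ long.
Some positive power of $\phi(g)$ is conjugate to an element of $\bfG_2(A_2)$.
So the eigenvalues of $\phi(g)$ are integral over $A_2$, and so is its trace.
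By \eqref{trace} this trace is $p(\phi(a))$ with $p$ monic, so $\phi(a)\in A_2$.
By symmetry, $\phi(A_1)=A_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $\calG=\hG(K)\rtimes\Aut(K)$ be the group of semilinear automorphisms of $\frg(K)$.
Under the hypotheses of Theorem~\ref{main} it is countable.

\begin{lemma}\label{icc}
The only probability measure on $\calG$ which is invariant under conjugation by $\Gamma$ is the Dirac mass at the identity.
\end{lemma}

\begin{proof}
An atom $g$ of such a measure centralizes a finite index subgroup of $\Gamma$.
So for some $m\geq1$ it centralizes all the groups $u_\alpha(mA)$, that is, it fixes all the vectors $mae_\alpha$ with $a\in A$.
Taking $a=1$ shows that the linear part of $g$ is trivial.
Then its field automorphism fixes $A$, so $g=1$.
\end{proof}

We prove Theorem~\ref{main} in a more precise form.
The passage from self-couplings to arbitrary couplings is Furman's argument \cite{furmanME}; general versions appear in \cite{kidaAmalgam,BFS}.

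\begin{theorem}\label{precise}
Assume that $K$ is not a number field and that $\Aut(K)$ is countable.
Let $\Omega$ be a coupling of $\Gamma$ with a countable group $\Delta$.
Then there are a homomorphism $\rho:\Delta\to\calG$ and a map $\Theta:\Omega\to\calG$ such that
\[ \Theta(\gamma\delta\omega)=\gamma\,\Theta(\omega)\,\rho(\delta)^{-1}, \]
the set $\Theta^{-1}(1)$ has positive measure, $\ker\rho$ is finite, and $\rho(\Delta)$ is commensurable with $\Gamma$.
\end{theorem}

\begin{proof}
By Proposition~\ref{couplings}, every ergodic coupling of $\Gamma$ with itself admits a map to $\calG$ which is equivariant for left and right multiplication, namely $\omega\mapsto\Psi(\omega)\circ\phi$.
Assembling these maps over the ergodic components gives the same statement for every coupling of $\Gamma$ with itself.

We apply this to the quotient of $\Omega\times\Omega$ by the diagonal action of $\Delta$.
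We get a map $\Xi:\Omega\times\Omega\to\calG$ which is invariant under that action and satisfies
\[ \Xi(\gamma_1\omega_1,\gamma_2\omega_2)=\gamma_1\,\Xi(\omega_1,\omega_2)\,\gamma_2^{-1}. \]

Consider the map
\[ (\omega_1,\omega_2,\omega_3)\mapsto\Xi(\omega_1,\omega_2)\,\Xi(\omega_2,\omega_3)\,\Xi(\omega_1,\omega_3)^{-1}. \]
It is invariant under the diagonal action of $\Delta$, and under the actions of $\Gamma$ on the second and third coordinates.
The quotient of $\Omega^3$ by these actions has finite measure.
The action of $\Gamma$ on the first coordinate preserves this measure and conjugates the values of the map.
By Lemma~\ref{icc}, the map is almost everywhere equal to $1$.

By Fubini's theorem we can choose $\omega_3$ so that $\Theta=\Xi(\cdot,\omega_3)$ is $\Gamma$-equivariant and
\[ \Xi(\omega_1,\omega_2)=\Theta(\omega_1)\Theta(\omega_2)^{-1}. \]
The $\Delta$-invariance of $\Xi$ then says that, for each $\delta\in\Delta$, the element $\rho(\delta)=\Theta(\delta\omega)^{-1}\Theta(\omega)$ does not depend on $\omega$.
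This defines a homomorphism with the required equivariance.

Multiplying $\Theta$ on the right by a constant, and conjugating $\rho$ accordingly, we arrange that $\Theta^{-1}(1)$ has positive measure.
Lemma~\ref{atomic} gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{OE}]
A stable orbit equivalence between a $\Gamma$-space $X$ and a $\Delta$-space $Y$ gives an ergodic coupling $\Omega$ with $X\simeq\Omega/\Delta$ and $Y\simeq\Omega/\Gamma$ \cite{furmanOE}.
Let $\rho$ and $\Theta$ be as in Theorem~\ref{precise}, and put $\Omega_1=\Theta^{-1}(1)$ and $\Delta_1=\rho^{-1}(\Gamma)$.
The groups $\Delta_1$ and $\rho(\Delta_1)$ have finite index in $\Delta$ and $\Gamma$ respectively.

By ergodicity, $\Theta$ takes its values in the single orbit $\Gamma\rho(\Delta)$.
So $\Omega$ is induced from the action on $\Omega_1$ of the stabilizer $\{(\rho(\delta),\delta)\mid\delta\in\Delta_1\}$.
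It follows that $Y$ is induced from the $\Delta_1$-space $\Omega_1$, and that $X$ is induced from the $\rho(\Delta_1)$-space $\Omega_1/\ker\rho$.
The two actions are therefore virtually conjugate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDL} U. Bader, B. Duchesne and J. L\'ecureux, \emph{Almost algebraic actions of algebraic groups and applications to algebraic representations}, Groups Geom. Dyn. 11 (2017), 705--738. Numbering as in arXiv:1411.5327.

\bibitem{BF} U. Bader and A. Furman, \emph{Algebraic representations of ergodic actions and super-rigidity}, arXiv:1311.3696.

\bibitem{BFS} U. Bader, A. Furman and R. Sauer, \emph{Integrable measure equivalence and rigidity of hyperbolic lattices}, Invent. Math. 194 (2013), 313--379.

\bibitem{BT} A. Borel and J. Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. 97 (1973), 499--571.

\bibitem{FMW} D. Fisher, D. Witte Morris and K. Whyte, \emph{Nonergodic actions, cocycles and superrigidity}, New York J. Math. 10 (2004), 249--269.

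\bibitem{furmanME} A. Furman, \emph{Gromov's measure equivalence and rigidity of higher rank lattices}, Ann. of Math. 150 (1999), 1059--1081.

\bibitem{furmanOE} A. Furman, \emph{Orbit equivalence rigidity}, Ann. of Math. 150 (1999), 1083--1108.

\bibitem{GHW} E. Guentner, N. Higson and S. Weinberger, \emph{The Novikov conjecture for linear groups}, Publ. Math. IH\'ES 101 (2005), 243--268.

\bibitem{GH} V. Guirardel and C. Horbez, \emph{Measure equivalence rigidity of $\operatorname{Out}(F_N)$}, arXiv:2103.03696.

\bibitem{kidaMCG} Y. Kida, \emph{Measure equivalence rigidity of the mapping class group}, Ann. of Math. 171 (2010), 1851--1901.

\bibitem{kidaAmalgam} Y. Kida, \emph{Rigidity of amalgamated free products in measure equivalence}, J. Topol. 4 (2011), 687--735.

\bibitem{rapinchuk} I. Rapinchuk, \emph{Linear representations of Chevalley groups over commutative rings}, Proc. London Math. Soc. 102 (2011), 951--983.

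\bibitem{shalom} Y. Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES 90 (1999), 145--168.

\bibitem{steinberg} R. Steinberg, \emph{Lectures on Chevalley groups}, University Lecture Series 66, Amer. Math. Soc., 2016.

\bibitem{taddei} G. Taddei, \emph{Normalit\'e des groupes \'el\'ementaires dans les groupes de Chevalley sur un anneau}, Contemp. Math. 55, part II (1986), 693--710.

\bibitem{vinberg} E. B. Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Math. USSR Izv. 5 (1971), 45--55.

\bibitem{zimmer} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Monographs in Mathematics 81, Birkh\"auser, 1984.

\bibitem{zimmerJAMS} R. J. Zimmer, \emph{Representations of fundamental groups of manifolds with a semisimple transformation group}, J. Amer. Math. Soc. 2 (1989), 201--213.

\end{thebibliography}

\end{document}
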